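# Decremental 2-Edge Connectivity in $(\log\log n)^{O(1)}$ Amortized Expected Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Monte Carlo data structure that maintains the bridges and the 2-edge-connected components of an arbitrary graph under edge deletions. Its expected total time is $(m+n)(\log\log n)^{O(1)}$, and queries take $(\log\log n)^{O(1)}$ time. For sparse graphs the best published amortized bound was $O((\log n\log\log n)^2)$, and $\Omega(\log n)$ time per operation is necessary once insertions are allowed. As a consequence, we decide whether a graph has a unique perfect matching in $(m+n)(\log\log n)^{O(1)}$ expected time.

## 1 Introduction

In the *decremental 2-edge connectivity* problem we are given a simple undirected graph $G$ with $n$ vertices and $m$ edges. We must list its bridges and then process an online sequence of the following operations.

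- $\mathtt{Delete}(e)$: Remove $e$ and list the edges that have just become bridges.
- $\mathtt{Conn?}(u,v)$: Decide whether $u$ and $v$ are connected.
- $\mathtt{2Conn?}(u,v)$: Decide whether two edge-disjoint paths join $u$ and $v$.
- $\mathtt{Size}(u)$: Return the number of vertices in the component of $u$.

When insertions are also allowed, connectivity can be maintained in $O(\log n(\log\log n)^2)$ amortized expected time [15], and $\Omega(\log n)$ is necessary [21]. The lower bound is proved on paths that are repeatedly cut and relinked. It therefore leaves open whether the central task of these algorithms, recovering from a deletion, needs logarithmic time. Łącki and Sankowski [18] conjectured that decremental connectivity in general graphs can be solved faster. We show that the cost drops exponentially, even for the harder problem of maintaining bridges.

**Theorem 1.1.** *There is a Monte Carlo data structure for decremental 2-edge connectivity that handles initialization and all deletions in $(m+n)(\log\log n)^{O(1)}$ expected total time. Each query takes $(\log\log n)^{O(1)}$ worst case time. For any constant $\gamma$, all outputs are correct with probability $1-n^{-\gamma}$, even if operations depend on earlier outputs.*

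**Corollary 1.2.** *A Las Vegas algorithm decides whether a graph has a unique perfect matching, and finds it if so, in $(m+n)(\log\log n)^{O(1)}$ expected time.*

### 1.1 Earlier Data Structures

**Insertions and Deletions.** Henzinger and King [11] and Holm, de Lichtenberg, and Thorup [12] obtained polylogarithmic amortized bounds for connectivity and 2-edge connectivity. The best published bounds we know are $O(\log n(\log\log n)^2)$ for the former, by Huang, Huang, Kopelowitz, Pettie, and Thorup [15], and $O((\log n\log\log n)^2)$ for the latter, by Holm, Rotenberg, and Thorup [14]. Meierhans, Probst Gutenberg, and Yeh [19] recently gave randomized polylogarithmic worst case bounds for both.

**Deletions Only.** Even and Shiloach [9] maintained connectivity in $O(mn)$ total time. For both problems, Thorup [23] achieved $O(m\log(n^2/m)+n\operatorname{polylog}n)$, and Aamand et al. [1] improved this to $O(m+n\log^7n)$. Linear time is known for connectivity in forests [5], planar graphs [18], and minor-free graphs [13]. None of these results improves on the fully dynamic bounds for general graphs with $O(n)$ edges. Amortization is essential: polylogarithmic worst case deletion time forces $\Omega(\log n/\log\log n)$ query time [4].

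Gabow, Kaplan, and Tarjan [10] reduced the unique perfect matching problem to decremental bridge finding. Its best bounds were accordingly $O(m(\log n\log\log n)^2)$ and $O(m+n\log^7n)$.

**Contribution.** Theorem 1.1 reduces the amortized cost of maintaining bridges in sparse graphs from roughly $\log^2n$ to $(\log\log n)^{O(1)}$. It does not reach linear total time, it is not Las Vegas, and it does not improve the fully dynamic bounds. We have not tried to optimize exponents.

The closest earlier work is [1]. Section 6 adapts its method of alternating sampling with the removal of small cuts. We also use the following known ideas:

- bounded-depth Even–Shiloach trees and ball growing [6], stacked with contraction as by Bernstein, Probst, and Wulff-Nilsen [7];
- XOR fingerprints of cuts [2, 16, 22];
- packing $O(\log\log n)$-bit fields into words [15, 24], and packed sorting [3];
- setting aside a connectivity certificate in order to certify higher connectivity [20].

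The new parts are a monotone hierarchy that attaches every vertex to a sparse random set, a way to scan the smaller side of a cut in sublinear time, and a small set of edges that accounts for all bridges.

**Organization of the Paper.** Section 2 fixes notation. Section 3 outlines the algorithm and states its two main lemmas. Sections 4–6 describe the modules, and Sections 7 and 8 prove the two lemmas. Section 9 proves Theorem 1.1 and Corollary 1.2.

## 2 Preliminaries

**Bounded Degree.** Replace every vertex of degree $d\ge2$ by a cycle of length $d$, and give each cycle vertex one of the $d$ edges. One vertex per cycle, and every vertex that is not replaced, has weight 1. The others have weight 0. Cycle edges are never deleted, so the bridges are unchanged.

From now on $G$ denotes this multigraph of maximum degree 3, and $n$ is its number of vertices. We assume that $n$ exceeds a suitable constant. We write $\lambda=\lceil\log\log n\rceil$ and $\hat O(x)=x\lambda^{O(1)}$.

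**Time.** Until Section 9 the deletion sequence is fixed in advance. *Time $0$* is the end of initialization, and *time $i$* is the end of the $i$th deletion.

**Dead Edges and Series.** An edge is *dead* if it lies on no cycle of the current graph, that is, if it has been deleted or is a bridge. Two edges are *in series* if every cycle contains both or neither. Both properties persist under deletions. An edge in series with a dead edge is dead.

**Black Boxes.** We use the following results.

**Theorem 2.1** ([12, 14]). *Consider an initially edgeless graph on at most $k$ vertices that undergoes edge insertions and deletions. A spanning forest, changing by $O(1)$ edges per update, can be maintained deterministically in $O(\log^2k)$ amortized time. With $O(\log^4k)$ amortized time per operation, one can also find a bridge in the component of a given vertex, if there is one.*

The spanning forest is stored in Euler tour trees [11]. These count distinguished vertices in a component, or on one side of a tree edge, in $O(\log k)$ time. They also list such vertices in $O(\log k)$ time each. Vertices are allocated on demand.

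**Lemma 2.2.** *Suppose that a graph of size $n^{O(1)}$ contains a fixed vertex set $T$ and is updated in batches. Suppose also that the partition of $T$ into components is only refined from one batch to the next. Then we can maintain the name, size, and member list of each class, so that the largest piece of a split class keeps its name. This costs $O(\log^2n)$ per update and $O(\log n)$ per renamed element. Each element is renamed at most $\log|T|$ times.*

*Proof.* Each piece of a split class lies in a component that contains an endpoint of an updated edge. For each such component, find its number of $T$-vertices and the old name of one of them. Then list and rename all pieces but the largest. ∎

### 2.1 Computational Model and Parameters

We use a word RAM with $\Theta(\log n)$-bit words, random words, and lookup tables built in $o(n)$ time. Let $c$ be a large constant. A *fingerprint* is a random string of $c\log n$ bits, and the fingerprint of a set is the XOR over its members. We analyze the run in which all fingerprint comparisons are truthful, and bound the failure probability in Section 9. The parameters are

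$$K=2^{160\lambda},\quad K'=\lceil cK\ln n\rceil,\quad \phi=\tfrac1{3\lambda},\quad R=\lceil\log_{1+\phi}3K'\rceil,\quad D=2R+1,$$

$$r=\lceil7\lambda/\log\lambda\rceil,\quad L=2rD,\quad \rho=2^{-30\lambda},\quad \Lambda=\lceil c\rho^{-2}\ln n\rceil,\quad M=\Lambda^2\lceil\log n\rceil^3 .$$

Thus $\log K'$, $D$, $r$, and $L$ are $\hat O(1)$, and $M=O(\log^{125}n)$. Since $D=O(\lambda^2)$, we have $D+1\le\lambda^3$, and hence

$$rD(D+1)^r=O(\log^{22}n).\tag{1}$$

## 3 Overview of the Algorithm

Earlier algorithms lose a logarithm in two places. Any deletion may force a repair of a global spanning forest. Also, scanning the smaller side of every split visits an edge $\log n$ times.

**Clusters.** We sample a $1/\operatorname{polylog}n$ fraction of the vertices as terminals. Outside a region with few inter-cluster edges, each vertex is attached to a terminal by a path through $\hat O(1)$ small clusters. The attachment trees have logarithmic size $\hat O(1)$, so repairing them is cheap. The attachments also give each vertex and edge one of $\hat O(1)$ *levels*, which never decreases.

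**Blocks.** We determine level by level which terminals are connected. Because levels are monotone, a certificate with $n/\operatorname{polylog}n$ changes suffices, and Theorem 2.1 can afford to process it. We still scan smaller sides, but we read $\log n/\hat O(1)$ vertices per word operation.

**Bridges.** A bridge with terminals on both sides must break this certificate. The edges that can break it alone are few, even when counted over all time. We hand them to a second, independent structure that watches them. Every other bridge is either found locally or is in series with a watched edge.

### 3.1 The Two Main Lemmas

Both lemmas hold with high probability for a fixed operation sequence.

**Lemma 3.1.** *There is a data structure with the following operations.*

1. *Delete an edge.*
2. *Watch an edge, that is, report it as soon as it is a bridge.*
3. *Answer $\mathtt{Conn?}$ and $\mathtt{Size}$ in $\hat O(1)$ time, provided that no edge is ever watched.*

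*With $k$ watched edges, the expected total update time is $\hat O(n)+O(k\log^5n)$.*

**Lemma 3.2.** *In $\hat O(n)$ expected total time, one can maintain three growing collections under deletions:*

- *a set $W$ of edges, with expected final size $O(n/\log^6n)$;*
- *a set of* declared *edges, each of which is dead;*
- *a set of* links*, each joining two edges in series.*

*At every time, each bridge is joined by a possibly empty chain of links to an edge that is deleted, is declared, or belongs to $W$.*

## 4 The Cluster Hierarchy

For each $j\in[1,r]$, put every vertex in $T_j$ independently with probability $1/K$. Each vertex of $\bigcup_jT_j$ gets a new pendant neighbor, called a *terminal*, attached by an edge called a *stem*. Let $T$ be the set of terminals and $N=|T|$, so that $\mathbb E N\le rn/K$. Call the enlarged graph $G^+$, and call the edges of $G$ *real*.

### 4.1 Clusters

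The vertices of $G$ are partitioned into *clusters*, each inducing a connected subgraph. A real edge is *internal* if its endpoints share a cluster, and *external* otherwise. Each cluster has a *stage* in $[1,r+1]$. Initially all clusters are singletons of stage 1.

Clusters merge only in a *promotion*, which unites some clusters of stage $j$ into one cluster of stage $j+1$. They split in two ways, and the fragments keep the stage.

- **(S1)** A cluster that is disconnected by a deletion splits into its components.
- **(S2)** After a deletion inside a cluster, the new bridges of its induced subgraph are *examined* in order of their indices. After a promotion, all bridges of the new cluster are examined in this order. If both sides of the examined bridge have at least two external edges, the cluster is split there and the bridge becomes external.

Between promotions, the number of external edges on a side of an internal bridge never increases. Indeed, a split of type (S2) elsewhere replaces at least two of them by one. This gives the following invariant.

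**Invariant 4.1.** *Every bridge of a cluster has a side with at most one external edge.*

### 4.2 Depths and Promotions

Let $u$ be a cluster of stage $j\le r$. A *portal* of $u$ is an edge to a cluster of lower stage, or a stem at a vertex of $T_j$. The cluster has a *depth* $d(u)$. Initial and newly promoted clusters have depth 1, and fragments inherit their depth. An edge at $u$ is *descending* if it is a portal or leads to a stage-$j$ cluster of depth $d(u)-1$.

At initialization, and after each deletion and the splits it causes, we process the stages $j=1,\ldots,r$ in order. While some stage-$j$ cluster $u$ has no descending edge, we increment $d(u)$. Choices are made by a fixed rule that ignores higher stages.

If $d(u)$ reaches $D+1$, we grow a ball around $u$ in the graph of stage-$j$ clusters. Let $a_q$ be the number of edges of this graph with an end within distance $q$ of $u$. Take the least $q\ge1$ with $a_q\le(1+\phi)a_{q-1}$, and promote the clusters within distance $q$ of $u$.

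Two facts hold throughout: a cluster with a portal has depth 1, and adjacent clusters of the same stage differ in depth by at most 1. Increments and splits preserve these facts. So does the arrival of a cluster in stage $j$, because its neighbors there either had a portal into it or have just arrived.

**Lemma 4.2.** *With high probability, every promoted ball has radius at most $R$ and at most $K'$ vertices.*

*Proof.* Call a cluster a *$j$-piece* at the moment it enters stage $j$. Define the *frozen graph* at time $i$ as follows. Apply (S1) and (S2) to all $j$-pieces created so far, as if none of their vertices were ever promoted again. Contract the resulting clusters to nodes, and omit the vertices that lie in no $j$-piece.

The frozen graph depends only on the deletions and on $T_1,\ldots,T_{j-1}$. Every actual stage-$j$ cluster is one of its nodes. Let $B(u)$ be the set of vertices in nodes within distance $R$ of a node $u$. If $|B(u)|>K'$, then $B(u)$ misses $T_j$ with probability at most $n^{-c}$. Assume that this never happens.

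We use induction over the promotions from stage $j$. Let $u$ reach depth $D+1$, and suppose that $B(u)$ meets $T_j$. Then some path $\pi$ from $u$ to $T_j$ stays in $j$-pieces and crosses at most $R$ edges between nodes. Consider the first promotion from stage $j$ whose ball meets $\pi$, and a vertex $y$ of $\pi$ in that ball. If it is the current promotion, take $y\in u$.

Just before that promotion, no vertex of $\pi$ had stage above $j$. Follow $\pi$ from $y$ until it ends or is about to enter a lower stage. This reaches a cluster with a portal after at most $R$ external edges, so the cluster of $y$ had depth at most $R+1$. But by induction and the choice of $y$, that cluster was within distance $R$ of a cluster of depth $D+1=2R+2$. This is a contradiction.

Hence $B(u)$ misses $T_j$, so $|B(u)|\le K'$ and $a_R\le3K'$. If $a_0=0$, then $q=1$. Otherwise $q>R$ would imply $a_R>(1+\phi)^R\ge3K'$. ∎

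The proof also shows that promoted clusters have depth at least $R+2$, and hence no portals. Let $X_j$ be the set of edges that are at some time external with an endpoint of stage $j$.

**Lemma 4.3.** $|X_{r+1}|=O(n/\log^7n)$.

*Proof.* A promotion from stage $j$ absorbs $a_{q-1}$ edges of $X_j$, which never return to that stage. At most $\phi a_{q-1}$ edges lead from the ball to other stage-$j$ clusters. An edge from the ball to a higher stage was counted in this way when its other endpoint left stage $j$. So at most $\phi|X_j|$ distinct edges ever leave a $(j+1)$-piece, and each leaves at most two.

It remains to count splits of type (S2). Give a cluster with $k$ external edges the potential $\max(k-3,0)$. Deletions do not increase the total, and each such split decreases it by 1. So stage $j+1$ has at most $2\phi|X_j|$ of these splits. Thus $|X_{j+1}|\le3\phi|X_j|=|X_j|/\lambda$. Finally, $\lambda^r\ge\log^7n$. ∎

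### 4.3 Levels and Junctions

A cluster of stage $j\le r$ and depth $d$ has *level* $2((j-1)D+d)-1$, an odd number below $L$. Its vertices have the same level. Terminals have level 0, and vertices of stage $r+1$ have level $\infty$.

The level of an edge of $G^+$ is the larger level of its endpoints, plus one if the edge is external and these levels are equal. Levels never decrease, since an edge loses the extra one only when an endpoint rises by at least two. Let $G_\ell$ consist of the vertices and edges of level at most $\ell$. Each $G_\ell$ only shrinks over time.

**The Forest.** Each cluster of stage at most $r$ keeps a spanning tree and one descending *parent edge*. The parent edge is replaced only when it stops being descending. These edges form a forest $F$ whose trees are rooted at terminals.

The *root path* of a vertex passes through at most $D$ clusters of each stage, and levels do not increase along it. Every tree has at most $(3K')^{rD+1}=2^{\hat O(1)}$ vertices. We find the root of a vertex in $\hat O(1)$ time by following parent edges.

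Every component of $G_\ell$ contains a terminal. Its set of terminals is called an *$\ell$-block*.

**Junctions.** We obtain $G_\ell$ from $G_{\ell-1}$ by adding *junctions*. Each junction is attached by *pins* to vertices of $G_{\ell-1}$, which we call the *sites* of the pins.

- For odd $\ell$, a junction is a cluster of level $\ell$. It has one pin for each edge to a vertex of lower level, including stems.
- For even $\ell$, a junction is an edge of level $\ell$. It has one pin at each endpoint.

Each edge gives rise to at most two pins per level, and each pin exists during one time interval.

**Lemma 4.4.** *Let $J$ be a junction of level $\ell$ at time $i\ge1$. Either all pins of $J$ belonged to one junction at time $i-1$, or they are all new and their sites lay in one component of $G_{\ell-1}$ at time $i-1$.*

*Proof.* For even $\ell$, the edge previously had level either $\ell$ or less than $\ell$, which gives the two cases.

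Let $\ell$ be odd. If $J$ is contained in an old cluster of level $\ell$, then its pins were pins of that cluster, because levels do not decrease. Otherwise all vertices of $J$ had level at most $\ell-2$, and the sites had level at most $\max(\ell-2,0)$. The edges inside $J$ and the edges of its pins then had level at most $\ell-1$, and they connect the sites. ∎

**Lemma 4.5.** *The clusters, levels, forest, and junctions can be maintained in $\hat O(n)$ total time. There are $\hat O(n)$ changes to $F$ and $\hat O(n)$ insertions, deletions, and moves of pins. Each pin moves to another junction $O(\log K')$ times.*

*Proof.* For each promoted ball, build both structures of Theorem 2.1 with $k=K'$. One maintains spanning trees and counts external edges. The other holds the ball without its examined bridges, and finds the new ones. Each operation costs $\hat O(1)$.

Every cluster keeps a list of its descending edges. An increment or a promotion scans all vertices involved. A split scans only the smaller fragment, which receives a new name and takes its pins with it. In each stage, a vertex takes part in at most $D$ increments and one promotion, and is in the smaller fragment at most $\log K'$ times. Every change to $F$ or to a pin is charged to one of these scans or to a deletion. ∎

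The remaining modules receive only the net changes between consecutive times, with cuts of $F$ performed before links.

## 5 Packed Euler Tours

For $\ell\in[1,L+1]$, let $F_\ell$ be the restriction of $F$ to the vertices of $G_{\ell-1}$. Each $F_\ell$ undergoes $\hat O(n)$ changes.

We store the Euler tour of each of its trees in a weight-balanced tree, which supports split and join in logarithmic time [8]. The tour has one element per vertex and two per edge. Each node of the balanced tree stores its size, its total weight, the root terminal if it is present, $O(1)$ XORs of fingerprints, and a bit telling whether some vertex below it is *marked*.

Links, cuts, and changes at a vertex take $\hat O(1)$ time. So does evaluating these aggregates over a tree, or over the subtree below an edge. Marked vertices are listed in $\hat O(1)$ time each.

Section 6 maintains a set of *arcs* on $F_\ell$. An arc is a pair of vertices, and each vertex has at most six arc ends. When an arc is created, it receives a fingerprint and an independent uniform *code* in $[1,M]$. Each tour element has six slots of $O(\lambda)$ bits for the codes of its arc ends, with 0 in unused slots.

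Choose $B=\Theta(\log n/\lambda)$ so that the slots of $B$ elements fit in a word. Every node of size at most $B$ also stores the concatenation of all slots below it. This is computed from its children in $O(1)$ time. By weight balance, the slots of a tour of length $s$ can be collected in packed form in $O(1+s/B)$ time.

**Lemma 5.1.** *Let $U\subseteq T$, and let the trees of $U$ in $F_\ell$ have $\nu$ vertices in total. Suppose that at most $2\Lambda$ arcs* cross*, meaning that they have exactly one end in these trees. Then the crossing arcs can be listed in $\hat O(\nu/\log n+|U|+M)$ expected time.*

*Proof.* Collect the packed slots and cut them into chunks of $M\lceil\log n\rceil$ slots. Using table lookups, tag each slot with its $O(\lambda)$-bit position in the chunk.

Sort each chunk by code with $O(\lambda)$ stable passes, one per bit. A pass handles $\Theta(\log n/\lambda)$ tagged slots per table lookup. Then locate the run of every code by binary search. This takes $\hat O(M)$ time per chunk, and there are $O(1+\nu/(M\log n))$ chunks. We now know the parity of the number of occurrences of each code.

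An arc that does not cross contributes zero or two occurrences. So every nonzero code with odd parity is the code of a crossing arc. For each occurrence of such a code, use its tag to retrieve the arc, and test whether the arc crosses. This takes $O(\log n)$ time per occurrence. The expected number of occurrences is $O(\Lambda+\nu\Lambda/M)$.

Finally, compare the fingerprint of the crossing arcs found with the XOR over all arc ends in the trees. They differ only if some crossing arc was missed. In that case, inspect all $\nu$ vertices directly. An arc is missed only if two crossing arcs share a code, which has probability $O(\Lambda^2/M)=O(\log^{-3}n)$. ∎

We return the arcs in sorted order, so codes and fingerprints have no influence on later decisions.

## 6 Maintaining the Blocks

The 0-blocks are singletons. Fix $\ell\in[1,L]$, and suppose that the $(\ell-1)$-blocks are maintained as in Lemma 2.2. In this section we call them simply *blocks*. A vertex of $G_{\ell-1}$ *lies in* the block of its component and in every superset of that block. A pin lies wherever its site lies.

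Let $h=\lceil\log n\rceil+1$. For each $t\in[0,h]$, a new pin joins the sample $S_t$ independently with probability $\rho$. These choices take $\hat O(1)$ random words and table lookups, plus time proportional to the number of successes.

### 6.1 Parts

We first define partitions $P_t^i$ and $Q_t^i$ of $T$, for each time $i$ and each *tier* $t\in[0,h]$. Let $P_0^i$ be the partition into blocks, and let $Q_0^i=\{T\}$. For $t\ge1$:

- $P_t^i$ arises from $P_{t-1}^i$ by merging the classes of any two $S_t$-pins that belong to the same junction and lie in the same class of $Q_{t-1}^i$.
- A class of $P_{t-1}^i$ is *closed* at tier $t$ if it is also a class of $P_t^i$.
- $Q_t^i$ is the coarsest partition in which every set closed at a tier at most $t$ and a time at most $i$ is a union of classes.

**Lemma 6.1.** *$P_t^i$ refines both $P_t^{i-1}$ and $Q_t^i$. Moreover, $P_h^i=Q_h^i$.*

*Proof.* We use induction on $t$. The case $t=0$ is clear.

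Consider two pins that cause a merge at tier $t$ and time $i$, and apply Lemma 4.4. If they are new, their sites lay in one block at time $i-1$. Otherwise they shared a junction at time $i-1$. They also shared a class of $Q_{t-1}^{i-1}$, because blocks and $Q_{t-1}$ are only refined. In both cases their sites lay in one class of $P_t^{i-1}$. So $P_t^i$ refines $P_t^{i-1}$.

By construction and induction, $P_t^i$ refines $Q_{t-1}^i$. A set closed at tier $t$ and time $i'\le i$ is a class of $P_t^{i'}$, and hence a union of classes of $P_t^i$. So $P_t^i$ refines $Q_t^i$.

Finally, we claim that a class of $P_t^i$ that is not a class of $Q_t^i$ has at least $2^t$ terminals. This is trivial for $t=0$. For $t\ge1$, such a class is not closed. It is therefore a union of at least two classes of $P_{t-1}^i$ inside one class of $Q_{t-1}^i$, and each has at least $2^{t-1}$ terminals by induction. As $2^h>N$, we get $P_h^i=Q_h^i$. ∎

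For a junction $J$ and a set $C$ of terminals, let $J(C)$ be the number of pins of $J$ that lie in $C$.

**Lemma 6.2.** *With high probability the following always holds. If $C$ is closed at tier $t$ and time $i$, and $Y$ is the class of $Q_{t-1}^i$ containing it, then*

$$\sum_J\min\{J(C),J(Y\setminus C)\}\le\Lambda .$$

*Proof.* The junctions and the partitions $P_{t-1}^i$ and $Q_{t-1}^i$ are independent of $S_t$. If the sum exceeds $\Lambda$, there are $\Lambda$ disjoint pairs of pins, each within one junction, with one pin in $C$ and one in $Y\setminus C$. If $C$ is closed, no pair is contained in $S_t$. This has probability at most $(1-\rho^2)^\Lambda\le n^{-c}$. Take a union bound over times, tiers, and classes. ∎

### 6.2 The Update Procedure

We maintain a partition of $T$ into *parts*. It starts as $\{T\}$ and equals $Q_h^i$ at time $i$.

Every pin starts as a *home* pin and may later be *exported*, permanently. A pin is *explicit* if it is exported or belongs to some $S_t$. Sites of explicit pins are marked in $F_\ell$. The home pins of a junction are kept in a linked list, and the sites of consecutive pins form the arcs of Section 5.

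**Invariant 6.3.** *All home pins of a junction lie in one part. A junction with an exported pin has either no home pins or more than $\Lambda$.*

We keep auxiliary graphs $A_1,\ldots,A_h,A_*$ under Lemma 2.2. Each has a vertex for every block, with the terminals of the block attached as leaves.

- An *$s$-group* is the set of $S_s$-pins of one junction that lie in one part. The graph $A_t$ has a vertex for each $s$-group with $1\le s\le t$. Each pin of the group is an edge from that vertex to the pin's block.
- The graph $A_*$ has a vertex for each junction with an explicit pin. Each explicit pin is an edge from that vertex to the pin's block.

For each $t$, we also keep the terminals in a search tree sorted by part and then by class in $A_t$. An update has three steps.

**Step 1.** Apply the changes to $F_\ell$, the pins, and the blocks. When a block splits, use the marks to find the explicit pins in the trees of renamed terminals, and move their edges. The sites of old pins stay in their parts. By Lemma 4.4, the pins of a new junction lie in one part. So the first half of Invariant 6.3 is preserved.

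**Step 2.** For $t=1,\ldots,h$, update the classes of $A_t$. Then call $\mathtt{Split}(C)$ for each closed class $C$ that is not yet a part.

When tier $t$ is reached, the parts refine $Q_{t-1}^i$ and are refined by $Q_h^i$. Consider two $S_s$-pins of one junction, where $s\le t$. If they share a class of $Q_{s-1}^i$, they share a class of $P_s^i$, and hence a part by Lemma 6.1. The converse is immediate. Therefore $A_t$ induces exactly $P_t^i$.

We test whether a class is closed by comparing its size with that of a class of $P_{t-1}^i$ inside it. After time 0, only classes produced by a split of $P_t$ need testing, since any other closed class was closed before. The whole step is skipped if no auxiliary graph has changed.

$\mathtt{Split}(C)$ divides the part $Y$ containing $C$ as follows.

1. Let $U$ be whichever of $C$ and $Y\setminus C$ has fewer terminals. List it from the search tree and make it a new part. Regroup the sampled pins in its trees.
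2. List the crossing arcs by Lemma 5.1. A junction with $a$ home pins in $C$ and $b$ in $Y\setminus C$ has at most $2\min(a,b)$ crossing arcs. By Lemma 6.2 there are at most $2\Lambda$ in all.
3. In each junction with a crossing arc, export the home pins on the side that has fewer of them. To find these, walk at most $\Lambda+1$ steps along the list in both directions from each crossing arc.

A call exports at most $\Lambda$ pins and restores the first half of Invariant 6.3.

**Step 3.** If a junction has an exported pin and at most $\Lambda$ home pins, export them all. Then update the classes of $A_*$.

**Lemma 6.4.** *With high probability, $A_*$ always induces the partition of $T$ into $\ell$-blocks. Over all levels, the expected number of pins that are ever explicit is $O(n/\log^{28}n)$, and the expected total time is $\hat O(n)$.*

*Proof.* Every path in $A_*$ represents a connection in $G_\ell$. For the converse, it suffices to show that the blocks of all pins of a junction are connected in $A_*$.

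Each part is connected in $A_h$ by Lemma 6.1, and therefore in $A_*$. This settles junctions with no exported pin. Junctions with no home pin are settled because all their pins are explicit. Any other junction has more than $\Lambda$ home pins. The home pins are determined independently of $S_0$, so one of them is in $S_0$ except with probability $(1-\rho)^\Lambda\le n^{-c}$. That pin connects the part of the home pins to the exported pins.

Next we count explicit pins. A level has $O(n)$ pins, of which $O(\rho hn)=O(n/\log^{29}n)$ are sampled in expectation. There are at most $N$ calls to $\mathtt{Split}$. Charge each export of Step 3 to a pin that $\mathtt{Split}$ exported from the same junction. That pin is charged at most $\Lambda$ in total, since its junction never has home pins again. So $O(N\Lambda^2)$ pins are exported per level, which is $\hat O(n/\log^{38}n)$ in expect. Summing over $L$ levels gives the stated count.

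The parts containing a vertex of $G_{\ell-1}$ form a decreasing chain. Each time the vertex is scanned, its part loses at least half its terminals. Hence the values $\nu$ in Lemma 5.1 sum to $O(n\log n)$, and the scans cost $\hat O(n+NM)$ per level. Walking along lists costs $\hat O(N\Lambda^2)$.

Each terminal or explicit pin is moved $O(\log n)$ times by splits of blocks, parts, and junctions. A move updates $O(h^2)$ auxiliary edges at $O(\log^2n)$ each. These costs are $o(n)$ in expectation. Maintaining the forests, pins, and arcs costs $\hat O(n)$ by Lemma 4.5. ∎

## 7 The Contracted Graph — Proof of Lemma 3.1

To watch an edge, we delete it from the hierarchy of Sections 4–6 but remember it. Call an edge *outer* if it is watched and not deleted, or if it is an external edge or a stem with an endpoint of stage $r+1$.

Let $\Gamma$ be the multigraph whose edges are the outer edges. Its vertices are the components of $G_L$ and those clusters of stage $r+1$ that have an outer edge. We attach each terminal as a leaf to the vertex of its component.

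Apart from these leaves and the omitted clusters, $\Gamma$ arises from $G^+$, including the watched edges, by contracting non-outer edges. So it has the same connectivity, and an outer edge is a bridge of $\Gamma$ exactly when it is a bridge of $G^+$. An omitted cluster is an entire component. We locate the contracted vertex of a given vertex in $\hat O(1)$ time.

**Maintaining $\Gamma$.** Mark the ends of outer edges in $F_{L+1}$. An end is moved when its terminal's $L$-block is renamed, when its vertex enters stage $r+1$, or when it is in the smaller fragment of a cluster of that stage. Each end and each terminal is moved $O(\log n)$ times. So $\Gamma$ undergoes $O((k+N+|X_{r+1}|)\log n)$ updates. By Lemma 4.3, applying Theorem 2.1 to them costs $O(n+k\log^5n)$ in expectation.

**Watched Edges.** Keep a copy of $\Gamma$ from which all bridges found so far are permanently removed. After each operation, repeatedly find and remove bridges in the components touched by updates. Report those that are watched.

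**Queries.** Suppose that no edge is watched. Every vertex of $\Gamma$ stores the name of its component, and every component stores its weight. An omitted cluster serves as its own name.

All changes caused by deleting $\{u,v\}$ occur in the component of that edge, so vertices that enter $\Gamma$ receive its old name. If $u$ or $v$ now lies in an omitted cluster, we see directly whether the component has split and what the weights are.

Otherwise a split is possible only if $\Gamma$ has changed, and then we can afford a connectivity query in $\Gamma$. If the component has split, rename the side with fewer vertices of $\Gamma$. Add up the weights of its clusters and of its terminals' trees. The other weight follows by subtraction.

To bound the renamings, use the potential $\sum_{x\in\Gamma}\log|\text{component of }x|$. A new vertex adds $O(\log n)$ to it, and a renamed vertex removes at least 1. Each renaming costs $O(\log n)$, so the total is $O(\log^2n)$ per update of $\Gamma$. ∎

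## 8 Accounting for the Bridges — Proof of Lemma 3.2

Run the hierarchy of Sections 4–6 on $G$, with no watched edges.

A real edge $f$ *isolates* a vertex $x$ in $G_{\ell-1}$ if every path from $x$ to $T$ in $G_{\ell-1}$ uses $f$. Then $f$ is on the root path of $x$, and the isolated vertices are exactly the subtree $V_f$ of $F_\ell$ below $f$. An edge $f$ of $F_\ell$ is isolating if and only if it is the only edge of $G_{\ell-1}$ that leaves $V_f$. Once $f$ isolates $x$, it does so for as long as $x$ stays in $G_{\ell-1}$.

### 8.1 The Rules

A *top edge* is a real edge between a vertex of $G_L$ and a vertex of stage $r+1$. Top edges belong to $X_{r+1}$. If $f$ is isolating in $G_L$, let $Z(f)$ be the set of top edges with an endpoint in $V_f$. The edges of $G$ that leave $V_f$ are then exactly $\{f\}\cup Z(f)$.

- **(R1)** Put into $W$ every edge of $X_{r+1}$ as it appears, and every real edge that carries an explicit pin.
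- **(R2)** For $\ell\le L$, put into $W$ every external edge that isolates, in $G_{\ell-1}$, the site of an explicit pin of level $\ell$.
- **(R3)** Consider the first time at which an edge $f$ is both external and isolating in $G_L$. If $Z(f)$ is empty, declare $f$. If an edge $f'$ is stored in a dictionary under the key $Z(f)$, link $f$ with $f'$. Otherwise put $f$ into $W$ and store it under this key.
- **(R4)** When (S2) examines an edge $f$ and leaves it internal, choose a side with at most one external edge. If that side has none, declare $f$. Otherwise link $f$ with that external edge.

Every cycle has an even number of edges leaving any vertex set. Hence declared edges are dead, and the links of (R4) join edges in series. In (R3), a current cycle has even intersection with both $\{f\}\cup Z(f)$ and $\{f'\}\cup Z(f)$. So $f$ and $f'$ are in series too.

**Implementation.** Give each edge of $G^+$ a fingerprint. Each vertex of $F_\ell$ stores the XOR over its edges in $G_{\ell-1}$, and in $F_{L+1}$ also the XOR over its top edges. In $\hat O(1)$ time we can then test whether an edge is isolating, test whether $V_f$ contains a marked site, and compute the fingerprint of $Z(f)$. This fingerprint is the key in a hash table.

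After an update, call a vertex of $G_{\ell-1}$ a *seed* if it is an endpoint of an edge that has just left $G_{\ell-1}$ or has just become external. The site of a pin of level $\ell$ that has just become explicit is also a seed. At time 0 every vertex is a seed. We test the at most $rD$ external edges on the root path of each seed. There are $\hat O(n)$ seeds in total.

This finds every edge to which (R2) or (R3) newly applies. The cases of a newly external edge and a newly explicit pin are immediate. In the remaining case, $f$ has just begun to isolate some vertex $x$. At the previous time, some path from $x$ to $T$ avoided $f$. It left the present set $V_f$ by an edge that has now left $G_{\ell-1}$. So $V_f$ contains a seed.

### 8.2 Every Bridge Is Accounted For

**Lemma 8.1.** *Let $f\notin W$ be an external edge. For each $\ell\le L$, any two terminals connected in $G_\ell$ are connected in $G_\ell-f$.*

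*Proof.* We use induction on $\ell$, the case $\ell=0$ being trivial. By Lemma 6.4, the terminals are connected in the graph $A_*$ of level $\ell$. By induction, each $(\ell-1)$-block is connected in $G_{\ell-1}-f$.

By (R2), the site of an explicit pin reaches some terminal in $G_{\ell-1}-f$. That terminal belongs to the block of the site. By (R1), the edge of the pin is not $f$. A junction that is a cluster is connected by internal edges, none of which is $f$. So every path in $A_*$ can be realized in $G_\ell-f$. ∎

Let $f\notin W$ be an external bridge of $G$. By (R1), it belongs to $G_L$. If it were not isolating there, both of its endpoints would reach terminals in $G_L-f$. Lemma 8.1 would then connect these terminals without $f$, which is impossible for a bridge. So (R3) has been applied to $f$, and $f$ is declared or is linked with an edge of $W$.

Now let $f$ be an internal bridge of $G$. It is a bridge of its cluster, so it has been examined since it was last promoted. At its last examination it was declared, or it was linked with an edge $g$ that was external at that moment.

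In the second case $g$ is dead. If $g$ is deleted or is external now, we are done by the previous paragraph. Otherwise $g$ is an internal bridge of $G$ whose last examination came later than that of $f$. Repeating the argument must therefore end, and it produces the required chain of links.

### 8.3 The Size of $W$

Rule (R1) contributes $O(n/\log^7n)$ edges in expectation, by Lemmas 4.3 and 6.4. The next lemma handles (R2).

**Lemma 8.2.** *Fix $x$ and $\ell$. At most $rD(D+1)^r$ edges are ever simultaneously external and isolating for $x$ in $G_{\ell-1}$.*

*Proof.* Call a walk from $x$ to $T$ in $G_{\ell-1}$ *monotone* if stages never increase along it. Its *profile* is $(n_r,\ldots,n_1)$, where $n_j$ is the number of its maximal subwalks inside a single cluster of stage $j$. Let $p(x)$ be the lexicographically least profile.

Every coordinate of $p(x)$ is at most $D$. Otherwise we could improve the walk by switching to a root path at its first vertex of the offending stage.

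Take an optimal walk at time $i$. If none of its vertices changed stage in the last update, it was monotone at time $i-1$. Its profile was no larger then, since clusters that keep their stage only split.

Otherwise, let $y$ be its first vertex that changed stage, and let $j$ be the new stage of $y$. Follow the walk to $y$, and continue along the old root path of $y$. This walk was monotone at time $i-1$, and its coordinates above $j$ were no larger. Its coordinate $j$ was strictly smaller, because $y$ then had a lower stage and now begins a new subwalk of stage $j$.

So $p(x)$ never decreases. It increases whenever an external edge isolating $x$ becomes internal, because the endpoints of that edge change stage and lie on every walk. There are thus at most $(D+1)^r$ periods in which $p(x)$ is constant. All edges counted in one period are external edges on the root path of $x$ at its end, and there are at most $rD$ of those. ∎

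By Lemma 6.4 and (1), rule (R2) contributes $O(n/\log^{28}n)\cdot O(\log^{22}n)=O(n/\log^6n)$ edges in expectation.

**Lemma 8.3.** *Rule (R3) puts $O(rD|X_{r+1}|)$ edges into $W$.*

*Proof.* Let $\mathcal Z_i$ be the family of nonempty sets $Z(f)$ at time $i$, taken over all isolating edges of $G_L$, internal or external. Each addition to $W$ uses a different set from $\bigcup_i\mathcal Z_i$. Each family $\mathcal Z_i$ is laminar, so it has at most $2|X_{r+1}|$ members.

First we show that the edges isolating a fixed vertex $x$ give at most $5rD$ different sets. Consider those inside one cluster $u$ on the root path of $x$. They are bridges of $u$ with nested sides $V_f\cap u$. By Invariant 4.1, the number of external edges on this side takes at most four values.

If two of these sides have equally many external edges, then the vertices of $u$ between them have no external edges. The two subtrees then differ only in these vertices, and they have the same top edges. So $u$ contributes at most four sets, and its parent edge contributes one more.

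Now let $Z(f)\in\mathcal Z_{i-1}$. Suppose that during update $i$, no top edge appears or disappears at a vertex of the old $V_f$. The lower endpoints of $Z(f)$ then remain in $G_L$ and remain isolated by $f$. Since $V_f$ can only shrink, the same set belongs to $\mathcal Z_i$.

An edge becomes a top edge at most once and ceases to be one at most once. Each such event removes at most $5rD$ sets from the family. So there are at most $10rD|X_{r+1}|$ removals, and at most $(10rD+2)|X_{r+1}|$ sets ever appear. ∎

By Lemma 4.3 this contribution is also $O(n/\log^6n)$. Lemma 3.2 follows. ∎

## 9 Proof of Theorem 1.1 and Corollary 1.2

**The Data Structure.** Run Lemma 3.2 on $G$, together with three independent copies of Lemma 3.1.

- The first copy runs on $G$ and watches each edge when it enters $W$.
- The second copy runs on $G$ and answers $\mathtt{Conn?}$ and $\mathtt{Size}$.
- The third copy runs on $G$ without its bridges and answers $\mathtt{2Conn?}$.

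Flag an edge when it is deleted, is declared, or is reported by the first copy. Propagate flags along links, including links created later. Flagged edges are dead, and by Lemma 3.2 every bridge is flagged. Each link is traversed $O(1)$ times.

We output the new bridges in order of their indices, using a van Emde Boas queue. We delete them from the third copy in the same order. That copy also receives each deletion of an edge it still contains.

The input of every copy is independent of its own random bits. For the third copy, this is because the set of bridges is determined by the graph. The expected total time is $\hat O(n)+O(\mathbb E|W|\log^5n)=\hat O(n)$.

**Failure Probability.** The exceptional events of Lemmas 4.2, 6.2, and 6.4 have total probability $n^{-c+O(1)}$. Until the first false fingerprint comparison, the sets being compared are independent of the fingerprints. There are $n^{O(1)}$ relevant pairs of sets, so a false comparison also has probability $n^{-c+O(1)}$.

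We stop the algorithm if its update time reaches $n^3$, which cannot happen without one of these failures. For large $c$, failing runs then add $O(1)$ to the expected time, and their probability is at most $n^{-\gamma}$.

Finally, correct outputs are determined by the graph. Fix the random bits of an adaptive adversary, and consider the operations it would issue if all outputs were correct. This is a fixed sequence, and the actual run follows it until the first failure. Theorem 1.1 follows. ∎

**Unique Perfect Matchings.** We use the algorithm of [10]. While a bridge exists, delete the bridge $\{u,v\}$ of least index.

- If the component of $u$ is now even, the edge belongs to no perfect matching.
- If it is odd, the edge belongs to every perfect matching. Record it, delete all edges at $u$ and $v$, and discard these two vertices.

Both steps preserve the number of perfect matchings. If all vertices are eventually discarded, the recorded edges form the unique perfect matching. Otherwise a nonempty bridgeless graph remains. By Kotzig's theorem [17], which says that a graph with a unique perfect matching has a bridge, the answer is then negative.

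As in [1], the run can be checked afterwards. Replay the deletions backwards with union–find to verify each bridge and each parity, and verify by depth-first search that the final graph is bridgeless. Repeating until the check succeeds proves Corollary 1.2. ∎

## 10 Conclusion

Under deletions alone, bridges and 2-edge-connected components can be maintained in $(\log\log n)^{O(1)}$ amortized expected time in every graph. This is exponentially below the lower bound for the fully dynamic problem.

Two obstacles separate our approach from linear total time. The depths of the clusters must range over $\Omega(\log\log n)$ values, and the packed scans read $\Omega(\log\log n)$ bits per vertex. It also remains open whether a Las Vegas or deterministic structure can achieve our bound, since we rely on fingerprints to conclude that no edge crosses a cut.
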